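\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Sine}{\mathsf{Sine}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\title{\large\bf A PHASE TRANSITION FOR ONE-DIMENSIONAL\\ LOG-GASES WITH SEVERAL SPECIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that logarithmic repulsion alone can cause a phase transition in a translation-invariant continuum gas on the line. The gas has $n\geq3$ species. Like particles repel with exponent $\beta$ and unlike particles with exponent $r\beta$, where $0<r<1$ is arbitrary. For all large $\beta$, the Dobrushin--Lanford--Ruelle (DLR) equations have at least $(n-1)!$ mutually singular stationary solutions of finite energy, one for each cyclic order of the species, and each of them breaks reflection symmetry. For $\beta<2$, thermodynamic limits have no such order. The uniqueness theorem for $\Sine_\beta$ therefore does not extend to multi-component log-gases. The proof finds an exact ferromagnetic Ising model with inverse-square couplings inside the gas, and controls the random geometry on which it lives uniformly in the temperature.
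\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting and motivation}

The one-dimensional log-gas has a single equilibrium state at every temperature, the $\Sine_\beta$ process. Several precise versions of this statement are now known. The process solves the canonical DLR equations, by Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM}, and is the only minimiser of the free energy, by Erbar, Huesmann and Lebl\'e \cite{EHL}. Assiotis \cite{A} showed that the DLR equations have no other stationary solution of finite energy. Assiotis and Suzuki \cite{AS} then proved tail triviality, and Chabredier and Lebl\'e \cite{CL} replaced stationarity by a bound on number fluctuations. For rational $\beta$, Bourgade and Huang \cite{BH} characterised the process by loop equations. In the plane, Boursier and Lebl\'e \cite{BL} obtained uniqueness at high temperature.

All of these results are on the uniqueness side of a basic question: can Coulomb or logarithmic repulsion between particles in the continuum produce several phases? See \cite{Lewin} for a survey. The question is especially delicate for the logarithm on the line, which is exactly borderline for long-range order. The proofs in \cite{EHL,A} use convexity of the energy in the gaps. They leave open whether uniqueness is forced by the logarithm and translation invariance, or is due to this convexity.

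We show that it is not forced. Fix an integer $n\geq2$ and numbers $r\in(0,1)$ and $\beta>0$, and put
\[
 \lambda=r\beta,\qquad \kappa=(1-r)\beta,\qquad
 K_{ab}=\lambda+\kappa\1_{\{a=b\}}\quad(1\leq a,b\leq n).
\]
Place $N$ particles of each of $n$ species on the circle $\T_N=\R/N\Z$. Write $a(i)$ for the species of particle $i$, and let $\bQ_N$ be the probability measure with density proportional to
\begin{equation}\label{EqModel}
 W(x_1,\ldots,x_{nN})=\prod_{i<j}\left|2\sin\frac{\pi(x_i-x_j)}{N}\right|^{K_{a(i)a(j)}}.
\end{equation}
There is no lattice, external field, hard core or attraction, and the matrix $K$ is positive definite. The excluded value $r=0$ gives $n$ independent circular $\beta$-ensembles, and $r=1$ gives one circular $\beta$-ensemble coloured at random. The weights \eqref{EqModel} are the one-dimensional form of the generalised plasma attached to Halperin's wave functions \cite{Halperin,FJ}. For $\kappa=2$ they are squared ground states of the $SU(n)$ Calogero--Sutherland model \cite{HH}.

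We prove that at low temperature the species follow one another in a single cyclic order along the whole line, apart from local defects. For $n=3$ the gas chooses between $\ldots123123\ldots$ and its mirror image $\ldots321321\ldots$. To our knowledge, this is the first translation-invariant continuum gas with purely logarithmic repulsion, in any dimension, for which several stationary Gibbs states of the same density are shown to exist.

The closest earlier results concern lattice models with inverse-square couplings. These are the phase transitions of Fr\"ohlich and Spencer \cite{FS} for the Ising chain, of Newman and Schulman \cite{NS} for percolation, and of Fr\"ohlich and Zegarlinski \cite{FZ} for the discrete Gaussian chain. The link between such chains and gases of logarithmic charges goes back to \cite{AY,KH}. In the continuum, the one-dimensional Coulomb gas, with potential $-|x|$, breaks translation symmetry at every temperature \cite{Kunz}. Phase transitions are also known for hard rods with long-range attraction \cite{Johansson} and for specially constructed radial potentials in three dimensions \cite{OpenAI}.

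\subsection{The DLR equations and main results}

A configuration $\gamma=(\gamma_1,\ldots,\gamma_n)$ is an $n$-tuple of locally finite counting measures on $\R$. We use the vague topology. We write $\gamma(B)=\sum_a\gamma_a(B)$, and $a(z)$ for the species of a particle $z$. Translations act by $(\theta_t\gamma)_a(B)=\gamma_a(B+t)$. A \emph{process} is a probability measure on configurations.

\begin{defn}\label{DefEnergy}
For a stationary process $\bP$, put $v(t)=\sum_a\E_{\bP}[(\gamma_a((0,t])-t)^2]$. We say that $\bP$ has \emph{finite energy} if
\[
 \sup_{t>0}\frac{v(t)}{1+t}<\infty,\qquad
 \int_1^\infty\frac{v(t)}{t^2}\dd t<\infty,\qquad
 \E_{\bP}\sum_{z\in\gamma\cap[0,1]}\sum_{z'}\log^+\frac1{|z-z'|}<\infty,
\]
where $z'$ runs over all particles other than $z$.
\end{defn}

The last two conditions express finiteness of the long-range and short-range parts of the logarithmic energy per unit length. A process of finite energy has no multiple points. By the ergodic theorem, each of its species has density one almost surely.

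\begin{defn}\label{DefDLR}
A stationary process $\bP$ of finite energy solves the \emph{canonical DLR equations} if the following holds for every bounded interval $\Lambda$. Given the configuration outside $\Lambda$ and the numbers $\gamma_1(\Lambda),\ldots,\gamma_n(\Lambda)$, the particles in $\Lambda$ have density proportional to
\begin{equation}\label{EqDLR}
 \prod_{i<j}|x_i-x_j|^{K_{a(i)a(j)}}\;
 \prod_i\ \lim_{p\to\infty}\prod_{z\in\gamma\setminus\Lambda,\ |z|\leq p}
 \left|1-\frac{x_i}{z}\right|^{K_{a(i)a(z)}}.
\end{equation}
\end{defn}

For one species these are the equations of \cite{DHLM,A}. We check in Section~\ref{SecLimit} that the limit in \eqref{EqDLR} exists.

Extending configurations periodically, we regard $\bQ_N$ as a stationary process. A \emph{thermodynamic limit} is a weak limit point of $\bQ_N$ as $N\to\infty$. Proposition~\ref{PropLimit} shows that thermodynamic limits exist, have finite energy and solve the DLR equations.

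A \emph{cyclic order} is a permutation $\tau$ of $\{1,\ldots,n\}$ consisting of one cycle. There are $(n-1)!$ of them. Given a length $M$, let $\sO_\tau(x)$ be the event that the window $(x-M,x+M)$ contains every species, and that $a(z')=\tau(a(z))$ for all consecutive particles $z<z'$ in the window. For fixed $x$ these events are disjoint.

\begin{thm}\label{ThmMain}
Let $n\geq3$, $r\in(0,1)$ and $\eta\in(0,1/2)$. There are $M,\beta_0<\infty$ such that, for every $\beta\geq\beta_0$, the canonical DLR equations have mutually singular stationary solutions $\bP_\tau$ of finite energy, indexed by the cyclic orders, with
\[
 \bP_\tau(\sO_\tau(x))\geq1-\eta\qquad(x\in\R).
\]
The reflection $x\mapsto-x$ maps $\bP_\tau$ to $\bP_{\tau^{-1}}\neq\bP_\tau$. Such a family is obtained from any thermodynamic limit by conditioning on translation-invariant events of positive probability.
\end{thm}

By the last assertion, these states are actually seen by the finite gas. The theorem follows from long-range order in $\bQ_N$, uniform in the size of the system.

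\begin{thm}\label{ThmOrder}
Let $n\geq2$, $r\in(0,1)$ and $\eta>0$. There are $M,\beta_0<\infty$ such that, for all $\beta\geq\beta_0$, $N\geq10M$ and $x\leq y$, the following holds with $\bQ_N$-probability at least $1-\eta$. The event $\sO_\tau(x)\cap\sO_\tau(y)$ occurs for some $\tau$, and
\[
 |\gamma_a((x,y])-\gamma_b((x,y])|\leq1\qquad\text{for all }a,b.
\]
\end{thm}

The order disappears at high temperature. For $a\neq b$, define the \emph{height} $h_{ab}\colon\R\to\Z$ by $h_{ab}(0)=0$ and
\[
 h_{ab}(y)-h_{ab}(x)=\gamma_a((x,y])-\gamma_b((x,y])\qquad(x\leq y).
\]

\begin{thm}\label{ThmHigh}
Let $n\geq2$, $r\in(0,1)$ and $\beta<2$, and let $\bP$ be a thermodynamic limit. Almost every ergodic component of $\bP$ is invariant under all permutations of the species. Moreover, for all $a\neq b$ and $T<\infty$,
\begin{equation}\label{EqRough}
 \lim_{L\to\infty}\frac1{L^2}\sum_{x,y=1}^L\bP\bigl(|h_{ab}(x)-h_{ab}(y)|<T\bigr)=0.
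\end{equation}
\end{thm}

In particular, for $\beta<2$ all cyclic orders occur with the same frequency in almost every configuration. For $n=2$ there is only one cyclic order, and Theorems~\ref{ThmOrder} and~\ref{ThmHigh} give a roughening transition for the height.

We do not locate the critical point, and we do not prove uniqueness at high temperature. We conjecture that for $n\geq3$ the order appears at $\kappa=n^2$. The heuristic is that an interface between two adjacent cyclic orders costs $(\kappa/n^2)\log L$ on scale $L$ and has entropy $\log L$; compare \cite{YK}.

\subsection{Strategy of proof}

Fix two species and condition on all positions, forgetting only which of the two species occupies which site. Two integrations by parts turn the remaining energy into a ferromagnetic interaction of the height with kernel $|x-y|^{-2}$. Now fix an integer level and condition also on the distance of the height from that level. The only randomness left is one sign for each excursion, and these signs form a ferromagnetic Ising model (Section~\ref{SecIsing}). Reflections of this kind are familiar for lattice surfaces \cite{CAP}. If the signs have long-range order, the height does not cross the level between two distant windows. Three levels confine it to two values, so the two species alternate. Doing this for all pairs fixes the cyclic order.

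The difficulty is that the Ising couplings are random and strongly dependent. They are weak where unlike particles nearly collide and where a species is absent. A renormalisation argument needs to know that such places do not cluster. We prove that any $k$ prescribed blocks are all bad with probability at most $\delta^k$. It is essential that the block length $M$ and the collision distance $\eps$ do not depend on $\beta$, because the effective coupling is of order $\kappa\eps^2/M^2$.

This estimate occupies Section~\ref{SecLocal}. Collisions and excess charge are controlled by moving one particle with the Poisson kernel. This is a one-dimensional form of Thoma's isotropic averaging \cite{Thoma}. Missing particles need another argument, since one species cannot be transported smoothly through the others. We combine the averaging inequality with the loop equation for transporting all species together. A linear combination of the two isolates the positive definite form $K$, and hence the density of each species.

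In Section~\ref{SecPerc} we adapt the renormalisation of Duminil-Copin, Garban and Tassion \cite{DGT} to environments satisfying the $\delta^k$ bound. Section~\ref{SecOrder} then proves Theorems~\ref{ThmOrder} and~\ref{ThmMain}. In Section~\ref{SecHigh} the same Ising model shows that a broken permutation symmetry would localise the height. An energy--entropy argument in the manner of Thouless \cite{Thouless,SS} rules this out for $\beta<2$.

\section{Setting and imported results}

This section collects the periodic kernels and the facts about the Ising model that we need.

\subsection{Periodic kernels}

Write $K_{ij}=K_{a(i)a(j)}$ for particle indices, and let $m=n\lambda+\kappa$ be the common row sum of $K$. The ratios $m/\lambda$, $m/\beta$ and $\kappa/\beta$ depend only on $n$ and $r$, and $K\geq\kappa\,\mathrm{Id}$ as a quadratic form. On $\T_N$, $|x|$ is the distance to $0$. For $y>0$ put
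\begin{gather*}
 \sg(x)=\log\left|2\sin\frac{\pi x}N\right|,\qquad c(z)=\frac\pi N\cot\frac{\pi z}N,\\
 P_y(x)=\frac1\pi\sum_{k\in\Z}\frac{y}{(x+kN)^2+y^2},\qquad
 \ell_y=\pi\int_0^yP_u\,\dd u.
\end{gather*}
The Poisson kernel $P_y$ is a probability density on $\T_N$ with Fourier multiplier $\ee^{-2\pi|k|y/N}$. Since $\sg(x)=-\sum_{k\geq1}k^{-1}\cos(2\pi kx/N)$, we have
\begin{equation}\label{EqSmoothing}
 P_y*\sg=\sg+\ell_y-\frac{\pi y}N,\qquad P_y*P_y=P_{2y}.
\end{equation}
The series for $P_y$ gives $P_u\geq(u/y)P_y$ for $u\leq y$, and then
\begin{equation}\label{EqKernelBounds}
 \ell_y\geq\frac{\pi y}2P_y,\quad
 \ell_1(x)\geq\frac12\log\Bigl(1+\frac1{|x|^2}\Bigr),\quad
 |P_y'|\leq\frac{P_y}y,\quad
 P_y\leq\frac1{\pi y}+\frac1N.
\end{equation}
Finally, $\operatorname{Im}c(x-\ii y)=\pi P_y(x)$ and $|c'(x-\ii y)|\leq\pi P_y(x)/y$. Convolution with $\operatorname{Re}c(\cdot-\ii y)$ has norm at most $\pi$ on $\mathrm L^2(\T_N)$, and
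\begin{equation}\label{EqCot}
 (c(z)-c(z'))\,c(z-z')=-c(z)c(z')-\frac{\pi^2}{N^2},\qquad c'=-c^2-\frac{\pi^2}{N^2}.
\end{equation}

\subsection{The imported results}

Apart from the ergodic theorems of Birkhoff and von Neumann, we use only the Edwards--Sokal coupling and the comparison of the random-cluster model with percolation \cite[Chapters 1 and 3]{Grimmett}.

\begin{prop}\label{PropFK}
Let finitely many signs $s_e\in\{\pm1\}$ have law proportional to $\exp(\sum_{e<e'}J_{ee'}s_es_{e'})$, with $J_{ee'}\geq0$. Given the signs, join each pair with $s_e=s_{e'}$ by a bond, independently, with probability $1-\ee^{-2J_{ee'}}$.
\begin{enumerate}
\item[\textup{(a)}] Given the bonds, the connected clusters carry independent uniform signs.
\item[\textup{(b)}] The bonds stochastically dominate independent bonds with probabilities $\tanh J_{ee'}\geq1-\ee^{-J_{ee'}}$.
\end{enumerate}
The law of the bonds is unchanged if one of the signs is fixed.
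\end{prop}

\section{Local estimates for the circular gas}\label{SecLocal}

This section proves that bad blocks are sparse. Throughout it, $C$ denotes a constant depending only on $n$, $r$ and a positive lower bound for $\lambda$. In particular, $C$ is uniform over $\beta\geq1/r$ and over $N$.

For a Lipschitz function $f\colon\T_N\to[0,1]$, let $\E^f$ denote expectation under the probability density proportional to
\[
 W\exp\Bigl(-\sum_{a(i)=1}f(x_i)\Bigr).
\]

\subsection{An averaging inequality}

The excess charge seen by particle $i$ at position $x$ and on scale $y$ is
\[
 \Gamma_i^y(x)=\sum_{j\neq i}K_{ij}\ell_y(x-x_j)-\pi my.
\]
We abbreviate $\Gamma_i^y=\Gamma_i^y(x_i)$. The next lemma gives it an exponential moment, even in the presence of an increasing weight. Here a function of the configuration is \emph{increasing} if adding a particle cannot decrease it.

\begin{lem}\label{LemAverage}
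Let $y\geq1$, let $B\subset\T_N$ be Borel and let $\Psi\geq0$ be increasing. Then
\[
 \E^f\sum_{i:\,x_i\in B}\1_{\{\Gamma_i^y\geq0\}}\ee^{\Gamma_i^y/2}\,\Psi(\gamma\setminus x_i)\leq C|B|\,\E^f\Psi(\gamma).
\]
\end{lem}

\begin{proof}
Fix $i$ and all other particles, and let $w(x)=\exp\sum_{j\neq i}K_{ij}\sg(x-x_j)$. Since $\sum_{j\neq i}K_{ij}\leq mN$, Jensen's inequality and \eqref{EqSmoothing} give
\[
 P_y*w\geq\exp(P_y*\log w)\geq w\,\ee^{\Gamma_i^y(\cdot)}.
\]
The conditional density of $x_i$ is proportional to $w$ times a factor in $[\ee^{-1},1]$. Hence, for every $G_i\geq0$ depending on a position and on the other particles,
\[
 \E^fG_i(x_i)\leq\ee\,\E^f\int_{\T_N}G_i(x)\,\ee^{-\Gamma_i^y(x)}P_y(x-x_i)\,\dd x.
\]
Apply this to each term in the statement, and use $\Psi(\gamma\setminus x_i)\leq\Psi(\gamma)$. It remains to show that, for almost every $x$,
\begin{equation}\label{EqMultiplicity}
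 \sum_i\1_{\{\Gamma_i^y(x)\geq0\}}\ee^{-\Gamma_i^y(x)/2}P_y(x-x_i)\leq C.
\end{equation}
If the sum is not empty, let $\Gamma=\Gamma_{i_0}^y(x)$ be the least non-negative value of $\Gamma_i^y(x)$. By \eqref{EqKernelBounds},
\[
 \sum_iP_y(x-x_i)\leq2+\frac2{\pi y}\sum_{j\neq i_0}\ell_y(x-x_j)\leq2+\frac{2m}\lambda+\frac\Gamma\lambda.
\]
Multiplying by $\ee^{-\Gamma/2}$ proves \eqref{EqMultiplicity}.
\end{proof}

We deduce bounds on local particle numbers and on near collisions.

\begin{lem}\label{LemCrowd}
\textup{(a)} For every arc $J$ of length one,
\[
 \E^f[\gamma(J)^2]\leq C,\qquad \E^f\sum_{x_i\in J}\sum_{j\neq i}\log^+\frac1{|x_i-x_j|}\leq C.
\]
\textup{(b)} Let $\lambda\geq1$ and $\eps\leq\ee^{-2\pi m/\lambda}$. Let $I_1,\ldots,I_k$ be arcs of length $M$ at mutual distance at least one. The $\bQ_N$-probability that each of them contains a particle at distance less than $\eps$ from another particle is at most $(CM\eps^{1/4})^k$.
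\end{lem}

\begin{proof}
(a) If $x_i\in J$, then $\Gamma_i^1\geq\frac12\lambda(\gamma(J)-1)\log2-\pi m$. This is at least $\lambda\gamma(J)/4$ once $\gamma(J)$ exceeds a constant. In that case $\sum_{x_i\in J}\ee^{\Gamma_i^1/2}\geq\lambda\gamma(J)^2/8$. The first bound now follows from Lemma~\ref{LemAverage} with $\Psi=1$. So does the second, since the inner sum is at most $(\Gamma_i^1+\pi m)/\lambda$.

(b) Let $E_l$ be the event in question for $I_l$, and let $\Psi$ be the indicator of $E_2\cap\dots\cap E_k$, which is increasing. On $E_1\cap\dots\cap E_k$, some particle $x_i\in I_1$ has
\[
 \Gamma_i^1\geq\lambda\log(1/\eps)-\pi m\geq\tfrac12\log(1/\eps),
\]
and its removal leaves $\Psi=1$. By Lemma~\ref{LemAverage},
\[
 \eps^{-1/4}\,\bQ_N(E_1\cap\dots\cap E_k)\leq CM\,\bQ_N(E_2\cap\dots\cap E_k).
\]
Induction on $k$ finishes the proof.
\end{proof}

\subsection{Blocks missing a species}

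The absence of a species is a decreasing event, so the last argument does not apply to it. We show instead that a bounded potential cannot expel a species from a union of long blocks.

\begin{lem}\label{LemHoles}
There is $M_0=M_0(n,r)$ with the following property. If $\lambda\geq1$, $M\geq M_0$, and $I_1,\ldots,I_k\subset\T_N$ are disjoint arcs of length $M$, then for each species $a$,
\[
 \bQ_N\bigl(\gamma_a(I_1\cup\dots\cup I_k)=0\bigr)\leq\ee^{-kM/4}.
\]
\end{lem}

\begin{proof}
By symmetry take $a=1$. Put $B=\bigcup_lI_l$. Let $\varphi$ vanish outside $B$ and be the symmetric tent of height one on each $I_l$. Thus $|\varphi'|\leq2/M$ and $\int\varphi=kM/2$. It suffices to prove that
\begin{equation}\label{EqHoleGoal}
 \E^{f}\sum_{a(i)=1}\varphi(x_i)\geq\frac{kM}4\qquad\text{for }f=t\varphi,\ 0\leq t\leq1.
\end{equation}
Indeed, the left-hand side is $-\frac{\dd}{\dd t}\log\E^0\exp(-t\sum_{a(i)=1}\varphi(x_i))$. The exponential moment at $t=1$ is then at most $\ee^{-kM/4}$, and it bounds the probability in the lemma.

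Put $Y=\sqrt M$. For $1\leq y\leq Y$ define the vector $\sigma=\sigma^y(x)\in\R^n$ of smoothed densities, and its total, by
\[
 \sigma_a=\sum_{a(i)=a}P_y(x-x_i),\qquad \bar\sigma=\sum_a\sigma_a.
\]
For a random function $X$ on $\T_N$, write
\[
 \langle X\rangle=\frac2{kM}\int\varphi(x)\,\E^fX(x)\,\dd x.
\]

\emph{Step 1: smoothing errors.} Divide $\T_N$ into unit cells $J$. By \eqref{EqKernelBounds}, $P_y(x-\cdot)$ varies by at most a factor $\ee$ on each cell. Lemma~\ref{LemCrowd}(a) and Minkowski's inequality give $\E^f[\bar\sigma(x)^2]\leq C$. Hence $\E^f[\gamma(J)(1+\bar\sigma(x))]\leq C$ for all $J$ and $x$. We also have
\[
 |\varphi(u)-\varphi(x)|\leq\min\Bigl(1,\frac{2|u-x|}M\Bigr)\bigl(\1_B(u)+\1_B(x)\bigr).
\]
Summing over cells, we obtain
\begin{equation}\label{EqCommutator}
\begin{split}
 &\E^f\int\sum_i|\varphi(x_i)-\varphi(x)|\,P_y(x-x_i)\,(1+\bar\sigma(x))\,\dd x\\
 &\qquad\leq CkM\int_\R\min\Bigl(1,\frac{1+|s|}M\Bigr)\frac{y\,\dd s}{s^2+y^2}\leq CkY\log M.
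\end{split}
\end{equation}

\emph{Step 2: an upper bound from averaging.} Lemma~\ref{LemAverage} gives $\E^f\sum_i\varphi(x_i)\Gamma_i^{2Y}\leq CkM$. Insert the bound $\ell_{2Y}\geq2\pi\int_1^YP_{2y}\,\dd y$, and add the diagonal terms $j=i$. Since $P_{2y}(0)\leq C/y$ and $\E^f\sum_i\varphi(x_i)\leq CkM$, we get
\[
 \int_1^Y\E^f\sum_i\varphi(x_i)\Bigl[\sum_jK_{ij}P_{2y}(x_i-x_j)-m\Bigr]\dd y\leq C\beta kM\log M.
\]
By the semigroup property, the bracket equals $\int P_y(x-x_i)[(K\sigma(x))_{a(i)}-m]\,\dd x$. We replace $\varphi(x_i)$ by $\varphi(x)$ inside this integral. By \eqref{EqCommutator}, the total error is at most $C\beta kY^2\log M$. As $Y^2=M$,
\begin{equation}\label{EqUpper}
 \int_1^Y\langle\sigma\cdot K\sigma-m\bar\sigma\rangle\,\dd y\leq C\beta\log M.
\end{equation}

\emph{Step 3: a lower bound from the loop equation.} Fix $z=x+\ii y$, and put $V(u)=\operatorname{Re}c(u-z)$ and $S_a=\sum_{a(i)=a}c(x_i-z)$. Then $\operatorname{Im}S=\pi\sigma(x)$. The tilted density is Lipschitz because $\lambda\geq1$. Integration by parts gives
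\[
 \E^f\Bigl[\sum_iV'(x_i)+\sum_{i<j}K_{ij}(V(x_i)-V(x_j))\,c(x_i-x_j)-\sum_{a(i)=1}f'(x_i)V(x_i)\Bigr]=0.
\]
By \eqref{EqCot}, the middle sum equals
\[
 -\frac12\operatorname{Re}\sum_{a,b}K_{ab}S_aS_b-\frac{\pi^2}2nm-\frac\beta2\sum_iV'(x_i).
\]
Since $K$ is positive definite, $\operatorname{Re}\sum_{a,b} K_{ab}S_aS_b\geq-\pi^2\sigma\cdot K\sigma$. Also $\sum_i|V'(x_i)|\leq\pi\bar\sigma/y$. Therefore
\begin{equation}\label{EqLoop}
 \frac{\pi^2}2\,\E^f[nm-\sigma\cdot K\sigma]\leq\frac{C\beta}y-\E^f\sum_{a(i)=1}f'(x_i)V(x_i).
\end{equation}
Integrate against $\varphi(x)\dd x$. In the last term $V$ becomes $\psi=\varphi*\operatorname{Re}c(\cdot-\ii y)$, and
\[
 \sum_J\sup_J\psi^2\leq C(\|\psi\|_2^2+\|\psi'\|_2^2)\leq C(\|\varphi\|_2^2+\|\varphi'\|_2^2)\leq CkM.
\]
At most $k(M+2)$ cells meet $B$. By Cauchy--Schwarz, the last term of \eqref{EqLoop} thus contributes at most
\[
 \frac CM\sum_{J\cap B\neq\varnothing}\sup_J|\psi|\leq Ck.
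\]
It follows that $\langle nm-\sigma\cdot K\sigma\rangle\leq C\beta/y$, and so
\begin{equation}\label{EqLower}
 \int_1^Y\langle nm-\sigma\cdot K\sigma\rangle\,\dd y\leq C\beta\log M.
\end{equation}

\emph{Step 4: conclusion.} With $\1=(1,\ldots,1)$ we have $K\1=m\1$, and hence
\[
 \kappa|\sigma-\1|^2\leq(\sigma-\1)\cdot K(\sigma-\1)=2(\sigma\cdot K\sigma-m\bar\sigma)+(nm-\sigma\cdot K\sigma).
\]
By \eqref{EqUpper} and \eqref{EqLower}, some $y\in[1,Y]$ satisfies $\langle(\sigma_1-1)^2\rangle\leq CM^{-1/2}\log M$. By \eqref{EqCommutator},
\[
 \Bigl|\frac2{kM}\E^f\sum_{a(i)=1}\varphi(x_i)-\langle\sigma_1\rangle\Bigr|\leq CM^{-1/2}\log M.
\]
These two bounds give \eqref{EqHoleGoal} for large $M$.
\end{proof}

\subsection{Good blocks}

Call an arc \emph{$\eps$-good} if it contains every species, and each particle in it is at distance at least $\eps$ from all other particles. Otherwise call it \emph{$\eps$-bad}.

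\begin{prop}\label{PropSparse}
For every $\delta\in(0,1)$ there are $M\geq1$ and $\eps\in(0,1)$, depending only on $n,r,\delta$, with the following property. Let $\lambda\geq1$, and let $I_0,\ldots,I_D\subset\T_N$ be consecutive arcs of length $M$ with total length at most $N-1$. Then any $k$ of these arcs are all $\eps$-bad with $\bQ_N$-probability at most $\delta^k$.
\end{prop}

\begin{proof}
An arc can be bad for one of $n+1$ reasons: one of the $n$ species is missing, or there is a near collision. There are $(n+1)^k$ ways to assign a reason to each arc. In each assignment some reason occurs at least $k/(n+1)$ times, and at least half of the arcs with that reason are pairwise non-adjacent. By Lemmas~\ref{LemCrowd}(b) and~\ref{LemHoles}, the probability is at most
\[
 (n+1)^k\max\bigl(\ee^{-M/4},CM\eps^{1/4}\bigr)^{k/(2n+2)},
\]
provided the maximum is less than one. Choose $M$ large and then $\eps$ small.
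\end{proof}

\section{The infinite-volume limit}\label{SecLimit}

This section shows that thermodynamic limits solve the DLR equations. The scheme is that of \cite{DHLM}. Here $\beta>0$ is arbitrary, and constants may depend on it.

We first bound the discrepancy. Let $v_N$ be the function $v$ of Definition~\ref{DefEnergy} for $\bQ_N$.

\begin{lem}\label{LemEnergy}
Uniformly in $N$, we have $v_N(t)\leq C(1+t)$ and $\int_1^\infty v_N(t)t^{-2}\dd t\leq C$.
\end{lem}

\begin{proof}
Let $Z$ be the mean of $W$ under the uniform measure. Restrict to configurations with one particle of each species in each unit cell. They have uniform measure $(N!/N^N)^n\geq\ee^{-nN}$. Apply Jensen's inequality on this set. Since $\int\sg=0$, unlike pairs contribute zero to the mean of $\log W$. Each species contributes $-\frac\beta2N\int_0^1\!\int_0^1\sg(u-u')\dd u\,\dd u'$. Relative entropy is non-negative, so
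\[
 \E_{\bQ_N}\log W\geq\log Z\geq\frac\beta2nN\log N-CN.
\]
On the other hand, $\sg\leq P_1*\sg+\pi/N$ by \eqref{EqSmoothing}, and $P_1*\sg(0)=-\log N+O(1)$. Put $\hat\gamma_a(k)=\sum_{a(j)=a}\ee^{2\pi\ii kx_j/N}$. Adding the diagonal terms and using $K\geq\kappa\,\mathrm{Id}$, we find
\[
 \log W\leq-\frac\kappa2\sum_{k\geq1}\frac{\ee^{-2\pi k/N}}k\sum_a|\hat\gamma_a(k)|^2+\frac\beta2nN\log N+CN.
\]
Thus $E_k=\sum_a\E_{\bQ_N}|\hat\gamma_a(k)|^2$ satisfies $\sum_{k\leq N}E_k/k\leq CN$.

By rotation invariance and Parseval's identity,
\[
 v_N(t)=\frac2{\pi^2}\sum_{k\geq1}\frac{E_k}{k^2}\sin^2\frac{\pi kt}N.
\]
Integrating over $t\in[0,1]$ and using Lemma~\ref{LemCrowd}(a) gives $\sum_{k>N}E_k/k^2\leq C$. For the terms with $k\leq N$, use $\sin^2s\leq|s|$ for the first claim. For the second, use $\int_0^\infty t^{-2}\sin^2(\pi kt/N)\dd t=\pi^2k/(2N)$.
\end{proof}

This bound makes the distant part of the exterior potential small, uniformly in $N$.

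\begin{prop}\label{PropLimit}
Thermodynamic limits exist. Each of them is stationary, is invariant under reflection and under permutations of the species, has finite energy, and solves the canonical DLR equations.
\end{prop}

\begin{proof}
The intensities are one, so $(\bQ_N)$ is tight. The symmetries pass to a limit $\bP$. Finite energy follows from Lemmas~\ref{LemCrowd}(a) and~\ref{LemEnergy} and Fatou's lemma.

Fix $\Lambda$. Let $p$ be large compared with $\sup_\Lambda|x|$, and let $N>2p$. For $x\in\Lambda$ put $\phi_x(z)=\sg(z-x)-\sg(z)$. On $p\leq|z|\leq N/2$ we have $|\phi_x(z)|\leq C_\Lambda/|z|$ and $|\phi_x'(z)|\leq C_\Lambda/z^2$. Since $\phi_x$ has mean zero over a period,
\[
 \int_{p<|z|\leq N/2}\phi_x(z)\,\dd z=-\int_0^x[\sg(p+s)-\sg(p-s)]\,\dd s=O_\Lambda(1/p).
\]
Let $D_a(z)$ be the absolute difference between $|z|$ and the number of $a$-particles between $0$ and $z$. Integration by parts bounds $\sup_{x\in\Lambda}|\sum_{z\in\gamma_a,\,p<|z|\leq N/2}\phi_x(z)|$ by
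\begin{equation}\label{EqTail}
 C_\Lambda\sum_\pm\Bigl[\frac{1+D_a(\pm p)}p+\frac{D_a(\pm N/2)}N+\int_p^{N/2}\frac{D_a(\pm z)}{z^2}\dd z\Bigr].
\end{equation}
By Lemma~\ref{LemEnergy}, this has expectation at most $C_\Lambda p^{-1/2}$.

The same computation applies to $\phi_x(z)=\log|1-x/z|$ under any stationary process of finite energy. Almost surely $D_a(z)/z\to0$ and $\int_{|z|>1}D_a(z)z^{-2}\dd z<\infty$. Hence the limit in \eqref{EqDLR} exists, uniformly on $\Lambda$, and its tail obeys the same bound in expectation.

Now consider the kernels which resample $\Lambda$, under $\bQ_N$ and according to \eqref{EqDLR} under $\bP$. Truncate both by discarding the exterior particles outside $[-p,p]$. The number $\gamma(\Lambda)$ is tight. So the expected total variation error of truncation tends to zero as $p\to\infty$, uniformly in $N$.

Fix $p$ and a bounded continuous local test function. Its means under the truncated circular kernels converge to its mean under the truncated kernel \eqref{EqDLR}, along any sequence of configurations whose limit has no particle in $\partial\Lambda\cup\{0,\pm p\}$. This condition holds $\bP$-almost surely. Let $N\to\infty$ along the subsequence, and then $p\to\infty$. We conclude that $\bP$ is invariant under the kernel \eqref{EqDLR}, which is the DLR equation.
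\end{proof}

\section{The hidden Ising model}\label{SecIsing}

This section identifies the conditional law of the excursions of the height. Fix $a\neq b$, a point $x_*\in\T_N$ and an integer $j$. Under $\bQ_N$ the height $h_{ab}$ is periodic, so
\begin{equation}\label{EqU}
 u=h_{ab}-h_{ab}(x_*)+j
\end{equation}
is a function on $\T_N$. It jumps by $\pm1$ at the positions $z_1,\ldots,z_{2N}$ of the particles of species $a$ and $b$. We call the arcs between consecutive $z_i$ \emph{gaps}. An \emph{excursion} is a maximal arc on which $u\neq0$; it may be the whole circle. On each excursion $e$, the function $u$ has a constant sign $s_e$.

Let $\mathcal G$ be the sigma-field generated by the particles of the other species, the set $\{z_1,\ldots,z_{2N}\}$, and the function $|u|$.

\begin{lem}\label{LemIsing}
Given $\mathcal G$, the signs $(s_e)$ form an Ising model with couplings
\begin{equation}\label{EqCoupling}
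 J_{ee'}=\frac\kappa2\int_e\int_{e'}\frac{\pi^2|u(x)||u(x')|}{N^2\sin^2(\pi(x-x')/N)}\dd x\,\dd x'
 \geq\frac\kappa2\int_e\int_{e'}\frac{\dd x\,\dd x'}{|x-x'|^2}.
\end{equation}
If $j\neq0$, the sign of the excursion containing $x_*$ is fixed. There is no other constraint.
\end{lem}

\begin{proof}
Let $q_i=1$ if $z_i$ has species $a$, and $q_i=-1$ if it has species $b$. A particle of any other species interacts with $a$ and $b$ in the same way. The exponent between $z_i$ and $z_{i'}$ is $\lambda+\kappa(1+q_iq_{i'})/2$. So, given the positions, the labellings with $\sum_iq_i=0$ have weights proportional to
\[
 \exp\Bigl(\frac\kappa2\sum_{i<i'}q_iq_{i'}\,\sg(z_i-z_{i'})\Bigr).
\]

Put $u_e=|u|\1_e$. Distinct excursions are separated by a gap on which $u=0$, so the measures $\dd u_e$ have disjoint supports. We have $\sum_iq_i\delta_{z_i}=\dd u=\sum_es_e\,\dd u_e$. This is a bijection between the labellings compatible with $\mathcal G$ and the choices of signs with $u(x_*)=j$.

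Pairs within one excursion contribute a constant. Two distinct excursions contribute
\[
 \frac\kappa2s_es_{e'}\iint\sg(x-x')\,\dd u_e(x)\,\dd u_{e'}(x').
\]
Integrate by parts in both variables, and use $-\sg''(x)=\pi^2N^{-2}\sin^{-2}(\pi x/N)\geq|x|^{-2}$.
\end{proof}

We may therefore add the bonds of Proposition~\ref{PropFK} and speak of clusters of excursions. The function $u$ has a constant sign on each cluster. Changing that sign exchanges the species $a$ and $b$ on the closure of the cluster, and changes nothing elsewhere.

\section{Percolation among sparse obstacles}\label{SecPerc}

This section proves the connectivity estimate which will be applied to the bonds. The block construction follows \cite{DGT}. What we add is that a product bound on the obstacles is inherited from one scale to the next, so the obstacles need not be independent.

\begin{lem}\label{LemPerc}
Let a random subset of $\{0,\ldots,D\}$ be declared closed, and the other sites open. Assume that any $k$ given sites are all closed with probability at most $\delta^k$. Independently, draw each edge $\{l,l'\}$ with probability $1-\exp(-A/|l-l'|^2)$. Suppose that $A\geq150$ and $p_0=2\delta+\ee^{-A}\leq10^{-15}$. Then any two distinct sites are joined by a path of open sites with probability at least $1-10^5p_0$.
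\end{lem}

\begin{proof}
We may assume that the two sites are $0$ and $D$. Put $L_0=2$ and $\vartheta_0=1$, and for $j\geq1$ put
\[
 \rho_j=10^{j+1},\qquad R_j=\rho_j^2,\qquad L_j=R_jL_{j-1},\qquad \vartheta_j=\vartheta_{j-1}-2/\rho_j\geq7/8.
\]
A \emph{$j$-block} is a set of $L_j$ consecutive sites. It is \emph{good} if the graph induced on its open sites has a component with at least $\vartheta_jL_j$ sites, and \emph{bad} otherwise. We call this component its \emph{giant}. If two good $j$-blocks share at least half of their sites, their giants intersect.

We claim that any $k$ disjoint $j$-blocks are all bad with probability at most $p_j^k$, where $p_j=10^{-6j}p_0$. A $0$-block is bad only if one of its two sites is closed or its edge is missing. This gives the claim for $j=0$.

Let $j\geq1$, and write $L=L_{j-1}$, $R=R_j$ and $\rho=\rho_j$. The \emph{sub-blocks} of a $j$-block $B$ are the $(j-1)$-blocks $b_0,\ldots,b_{2R-2}$, where $b_t$ starts $tL/2$ sites after the start of $B$. Those of even index partition $B$. If all sub-blocks are good, then $B$ is good and its giant contains all of theirs.

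Suppose that some sub-block is bad, but no two disjoint ones are. If $b_t$ is the first bad one, all sub-blocks other than $b_t$ and $b_{t+1}$ are good. The giants to their left lie in one component of $B$, and so do the giants to their right. If $t<2\rho$ or $t+1+2\rho>2R-2$, one of these components has at least $\vartheta_{j-1}(R-\rho-1)L$ sites, so $B$ is good. In the remaining case $B$ is good as soon as the two components are joined, since together they have at least $\vartheta_{j-1}(R-1)L$ sites.

In this last case, consider the edges between the giants of $b_{t-2s}$ and $b_{t+1+2s'}$, for $1\leq s,s'\leq\rho$. These edges are distinct, and their lengths lie between $L$ and $2(s+s')L$. Let $\mathcal F$ be generated by the closed set and the edges of length less than $L$. It determines the states and giants of all $(j-1)$-blocks. Given $\mathcal F$, the probability that all the edges just listed are absent is at most
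\[
 \exp\Bigl(-\frac A4\Bigl(\frac78\Bigr)^2\sum_{s,s'=1}^\rho\frac1{(s+s')^2}\Bigr)\leq R^{-3}.
\]
Here we used that the double sum is at least $\frac12\log(\rho/2)\geq\frac18\log R$.

Disjoint $j$-blocks are independent given $\mathcal F$. Hence disjoint blocks $B_1,\ldots,B_k$ are all bad with conditional probability at most
\[
 \prod_{l=1}^k\Bigl(\sum_{\{b,b'\}}\1_{\{b\text{ and }b'\text{ bad}\}}+R^{-3}\sum_b\1_{\{b\text{ bad}\}}\Bigr).
\]
The sums run over the disjoint pairs of sub-blocks of $B_l$, and over the sub-blocks of $B_l$. After expanding the product, each term involves only disjoint $(j-1)$-blocks. By induction, the expectation is at most $(2R^2p_{j-1}^2+2R^{-2}p_{j-1})^k$. Finally,
\[
 2R^2p_{j-1}+2R^{-2}\leq2\cdot10^{10-2j}p_0+2\cdot10^{-8}\leq10^{-6},
\]
which proves the claim.

Choose $J$ with $L_J\leq D+1<L_{J+1}$. Join the leftmost $J$-block to the rightmost by a chain of at most $2R_{J+1}$ $J$-blocks, each sharing at least half of its sites with the next. Suppose that all blocks of the chain are good. Suppose also that, for $1\leq j\leq J$, all sub-blocks of the leftmost and rightmost $j$-blocks are good. Then $0$ lies in the giant of the leftmost block at every level, and $D$ in that of the rightmost, so $0$ and $D$ are connected. These conditions fail with probability at most $\sum_{j\geq0}4R_{j+1}p_j\leq10^5p_0$.
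\end{proof}

\section{Cyclic order at low temperature}\label{SecOrder}

\subsection{From heights to cyclic orders}

The following deterministic lemma converts confinement of the heights into order of the species.

\begin{lem}\label{LemCombinatorial}
Consider a configuration without multiple points, and two windows $(x-M,x+M)$ and $(y-M,y+M)$ with no particle at their endpoints. Suppose that each window contains every species. Suppose that each $h_{ab}$ takes at most two values on their union, and that these are consecutive. Then $\sO_\tau(x)\cap\sO_\tau(y)$ holds for some cyclic order $\tau$.
\end{lem}

\begin{proof}
Within a window, every species $b\neq a$ must occur between two $a$-particles, since otherwise $h_{ab}$ would rise by two. So any $n$ consecutive particles have distinct species. The sequence of species in each window is therefore periodic with period $n$. It remains to compare the linear orders in which the species first appear in the two windows.

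At the left end of either window, $h_{ab}$ has its lower value exactly when $a$ appears before $b$ in that window. Let $d_a$ be the number of $a$-particles between the two left ends, and assume $x\leq y$. Then $d_a-d_b$ is the increment of $h_{ab}$ between these ends, so $|d_a-d_b|\leq1$. Let $S$ be the set of species for which $d_a$ is largest.

If $d_a=d_b$, then $a$ and $b$ appear in the same order in both windows. If $a\in S$ and $b\notin S$, then $a$ precedes $b$ in the first window and follows it in the second. Thus $S$ is an initial segment of the first order, and the second order is obtained by moving it to the end. The two linear orders define the same cyclic order.
\end{proof}

\subsection{Long-range order in finite volume}

\begin{proof}[Proof of Theorem~\ref{ThmOrder}]
Let $\delta>0$ be small, take $M$ and $\eps$ from Proposition~\ref{PropSparse}, and assume $\lambda\geq1$. Put
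\[
 A=\frac{\kappa\eps^2}{72M^2}.
\]
The heights are periodic, so we may assume $0\leq y-x\leq N/2$. Let $I_l=[x+(l-1)M,x+lM)$ for $0\leq l\leq D$, where $D$ is least such that these arcs cover both windows. Their total length is at most $N/2+3M\leq N-1$. Let $\mathcal L$ be the set of indices of the arcs meeting the windows. Then $0\in\mathcal L$ and $|\mathcal L|\leq5$, and each window contains the interior of one of these arcs.

Fix $a\neq b$ and $j\in\{-1,0,1\}$, and define $u$ by \eqref{EqU} with $x_*=x$. Call the site $l$ \emph{open} if $I_l$ contains at least one $z_i$, and every $z_i\in I_l$ is at distance at least $\eps$ from all the others. This property is $\mathcal G$-measurable, and it holds if $I_l$ is $\eps$-good. By Proposition~\ref{PropSparse}, the closed sites satisfy the hypothesis of Lemma~\ref{LemPerc}.

For an open site $l$, take the first point $z_i$ of $I_l$. Since $u$ jumps at $z_i$, it is non-zero on at least one of $(z_i-\eps/2,z_i)$ and $(z_i,z_i+\eps/2)$. Call the first such interval $\Delta_l$, and let $e(l)$ be the excursion containing it. The intervals $\Delta_l$ are disjoint. For $l\neq l'$, points of $\Delta_l$ and $\Delta_{l'}$ are within distance $3M|l-l'|$. Hence \eqref{EqCoupling} gives
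\[
 J_{ee'}\geq\sum_{l:\,e(l)=e}\ \sum_{l':\,e(l')=e'}\frac A{|l-l'|^2}\qquad(e\neq e').
\]
By Proposition~\ref{PropFK}(b), given $\mathcal G$ we can couple the bonds with the edges of Lemma~\ref{LemPerc} so that, whenever two open sites $l,l'$ are joined by an edge, $e(l)$ and $e(l')$ lie in the same cluster. If $\delta$ is small and $A$ is large, then outside an event of probability $4\cdot10^5(2\delta+\ee^{-A})$ all sites of $\mathcal L$ are open and all the excursions $e(l)$, $l\in\mathcal L$, lie in one cluster.

Next let $l\in\mathcal L$ be open. At most $M/\eps+2$ gaps meet $I_l$. Each has an endpoint in $I_l$, and so has length at least $\eps$. By \eqref{EqCoupling}, every excursion $e\neq e(l)$ meeting $I_l$ has $J_{e,e(l)}\geq A$. Given $\mathcal G$, it is therefore bonded to $e(l)$ with probability at least $1-\ee^{-A}$.

It follows that $u$ takes both a positive and a negative value on $\mathcal I=\bigcup_{l\in\mathcal L}I_l$ with probability at most
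\[
 \zeta=4\cdot10^5(2\delta+\ee^{-A})+5(M/\eps+2)\ee^{-A}.
\]
Take a union bound over $a,b$ and $j$. With probability at least $1-3n^2\zeta-5\delta$, none of these functions takes both signs on $\mathcal I$, and all the arcs $I_l$ with $l\in\mathcal L$ are $\eps$-good.

Work on this event. The choice $j=1$ gives $u(x)=1$, and hence $h_{ab}-h_{ab}(x)\geq-1$ on $\mathcal I$. The choice $j=-1$ gives $h_{ab}-h_{ab}(x)\leq1$ there. The choice $j=0$ shows that the values $1$ and $-1$ do not both occur. So $h_{ab}$ takes at most two consecutive values on $\mathcal I$. In particular $|h_{ab}(y)-h_{ab}(x)|\leq1$, and Lemma~\ref{LemCombinatorial} applies.

To finish, first choose $\delta$ small in terms of $n$ and $\eta$. This fixes $M$ and $\eps$ independently of $\beta$. Then $A\to\infty$ as $\beta\to\infty$, so $3n^2\zeta+5\delta\leq\eta$ for all large $\beta$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{ThmMain}}

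\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Take $M$ and $\beta_0$ from Theorem~\ref{ThmOrder}, applied with $\eta^2$ in place of $\eta$. Let $\beta\geq\beta_0$, and let $\bP$ be a thermodynamic limit. Almost surely it has no multiple points and no particle at a given location. So the events $\sO_\tau(x)$ are continuity sets for $\bP$, and
\[
 \sum_\tau\bP\bigl(\sO_\tau(x)\cap\sO_\tau(y)\bigr)\geq1-\eta^2\qquad(x,y\in\R).
\]

Define the frequency of the order $\tau$ by
\[
 F_\tau=\liminf_{L\to\infty}\frac1{2L}\int_{-L}^L\1_{\sO_\tau(x)}\,\dd x.
\]
By the ergodic theorem this is almost surely a limit. Averaging the previous display over $x$ and $y$ gives $\E_{\bP}\sum_\tau F_\tau^2\geq1-\eta^2$. Since $\sum_\tau F_\tau\leq1$, we get $\E_{\bP}\max_\tau F_\tau\geq1-\eta^2$. By Markov's inequality, the events
\[
 \mathsf E_\tau=\{F_\tau\geq1-\eta\}
\]
have total probability at least $1-\eta$. They are disjoint because $\eta<1/2$. Permutations of the species preserve $\bP$ and act transitively on cyclic orders. Hence all the $\mathsf E_\tau$ have the same positive probability.

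Put $\bP_\tau=\bP(\,\cdot\mid\mathsf E_\tau)$. These measures are mutually singular. The event $\mathsf E_\tau$ is translation invariant, so $\bP_\tau$ is stationary. Its density with respect to $\bP$ is bounded, so it has finite energy. The event $\mathsf E_\tau$ is also unaffected by any change of the configuration in a bounded interval. Conditioning on it therefore preserves the conditional laws \eqref{EqDLR}, and $\bP_\tau$ solves the DLR equations by Proposition~\ref{PropLimit}.

By stationarity, $\bP_\tau(\sO_\tau(x))=\E_{\bP_\tau}F_\tau\geq1-\eta$. Finally, reflection preserves $\bP$ and exchanges $F_\tau$ with $F_{\tau^{-1}}$, and $\tau^{-1}\neq\tau$ when $n\geq3$.
\end{proof}

\section{Absence of order at high temperature}\label{SecHigh}

This section proves Theorem~\ref{ThmHigh}. Fix a thermodynamic limit $\bP$ and species $a\neq b$, and write $h=h_{ab}$. Transpositions generate all permutations, so the theorem follows from Propositions~\ref{PropSymmetry} and~\ref{PropRough}.

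\subsection{A rough height restores the symmetry}

The first step holds at every temperature. If the height is rough, two distant windows are often separated by the level of the height at a third point. The species can then be exchanged in one window without touching the other.

\begin{prop}\label{PropSymmetry}
If \eqref{EqRough} holds for every $T$, then almost every ergodic component of $\bP$ is invariant under the exchange of $a$ and $b$.
\end{prop}

\begin{proof}
Let $F$ be a continuous local function with $|F|\leq1$ which changes sign under the exchange. Put
\[
 G_R(x)=\frac1{2R}\int_{x-R}^{x+R}F(\theta_t\gamma)\,\dd t.
\]
This depends only on a compact interval $\Lambda_x$ centred at $x$. As $R\to\infty$ it converges in $\mathrm L^2(\bP)$ to an invariant function $G$, which is the mean of $F$ in the ergodic component. It suffices to prove that $G=0$, since a countable family of such $F$ determines whether a process is invariant under the exchange.

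Work first under $\bQ_N$, with $u=h-h(x_*)$. Consider the event that $u$ does not vanish on $\Lambda_x\cup\Lambda_y$, and that these two intervals lie in different clusters. It is determined by $\mathcal G$ and the bonds. On this event, changing the sign of the cluster of $\Lambda_y$ reverses $G_R(y)$ and preserves $G_R(x)$. By Proposition~\ref{PropFK}(a), the product $G_R(x)G_R(y)$ has mean zero on this event. The event certainly holds if $u>0$ on $\Lambda_x$ and $u<0$ on $\Lambda_y$. Hence
\begin{equation}\label{EqSeparated}
 \E\bigl[G_R(x)^2;\ u>0\text{ on }\Lambda_x,\ u<0\text{ on }\Lambda_y\bigr]\leq\E\bigl[(G_R(x)-G_R(y))^2\bigr].
\end{equation}
The integrands are bounded and $\bP$-almost surely continuous, so \eqref{EqSeparated} also holds under $\bP$.

Given $\zeta\in(0,1)$, choose $R$ with $\|G_R(0)-G\|_2\leq\zeta$. Then choose $T$ with $\bP(\gamma(\Lambda_0)\geq T)\leq\zeta$. The oscillation of $h$ on $\Lambda_x$ is at most $\gamma(\Lambda_x)$, so \eqref{EqSeparated} gives
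\[
 \E_{\bP}\bigl[G^2;\ h(y)+T\leq h(x_*)\leq h(x)-T\bigr]\leq4\zeta^2+2\zeta+2\zeta\leq8\zeta.
\]
Take any three points. Either two of their heights differ by less than $T$, or the event in the last display holds for one of the six orderings of the points. Averaging over triples in $\{1,\ldots,L\}$, we obtain
\[
 \E_{\bP}[G^2]\leq48\zeta+\frac3{L^2}\sum_{x,y=1}^L\bP(|h(x)-h(y)|<T).
\]
Let $L\to\infty$ and then $\zeta\to0$.
\end{proof}

\subsection{The height is rough for \texorpdfstring{$\beta<2$}{beta<2}}

Moving one particle a distance $L$ costs a factor $L^{-\beta}$, and there are of order $L^2$ such moves. If the height were localised, the move could be read off from its result. The total probability would then exceed one.

\begin{prop}\label{PropRough}
If $\beta<2$, every stationary solution $\bP$ of the canonical DLR equations with finite energy satisfies \eqref{EqRough} for every $T$.
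\end{prop}

\begin{proof}
Suppose that \eqref{EqRough} fails for some $T$.

\emph{Step 1: localisation.} This is a standard cocycle argument; compare \cite{AGL}. The map $\Theta(\gamma,j)=(\theta_1\gamma,j+h(1))$ preserves the product of $\bP$ with counting measure on $\Z$. For $\Phi_0=\1_{\{|j|\leq T\}}$, the scalar product of $\Phi_0\circ\Theta^x$ and $\Phi_0\circ\Theta^y$ is at least $\bP(|h(x)-h(y)|<T)$. By von Neumann's theorem, the Ces\`aro averages of $\Phi_0\circ\Theta^x$ converge to a non-zero invariant function $\Phi\geq0$ in $\mathrm L^2$.

The event $\Omega=\{\Phi(\gamma,\cdot)\neq0\}$ is $\theta_1$-invariant and has positive probability. On $\Omega$, let $H(\gamma)$ be the least maximiser of $\Phi(\gamma,\cdot)\in\ell^2(\Z)$. Invariance of $\Phi$ gives $h(x)=H(\theta_x\gamma)-H(\gamma)$ for $x\in\Z$. Fix $\alpha\in(0,1)$ so small that $\E_{\bP}[\ee^{\ii\alpha H};\Omega]\neq0$. For any configuration, define
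\[
 \mu(\gamma)=\lim_{l\to\infty}\frac1l\sum_{x=1}^l\ee^{\ii\alpha h(x)},
\]
with $\mu=0$ if the limit does not exist. By Birkhoff's theorem, almost surely on $\Omega$ the limit exists and equals the corresponding limit to the left. By the choice of $\alpha$, it is non-zero on a part of $\Omega$ of positive probability.

\emph{Step 2: regular cells.} Let
\[
 U(t)=\lim_{p\to\infty}\sum_{z\in\gamma,\ |z|\leq p}K_{a,a(z)}\log|1-t/z|.
\]
The limit exists by the proof of Proposition~\ref{PropLimit}. Since $\gamma([p,p+1])/p\to0$ as $p\to\pm\infty$, translating $\gamma$ by an integer translates $U$ and adds a constant to it.

Let $\xi\in\Z$. If the cell $(\xi,\xi+1)$ contains an $a$-particle, let $z_\xi$ be the first one, and put
\[
 U_\xi=\lim_{t\to z_\xi}\bigl[U(t)-\beta\log|t-z_\xi|\bigr],\qquad
 Y_\xi=\int_\xi^{\xi+1}\ee^{U(t)-U_\xi}\dd t>0.
\]
Given an integer $R$, call $\xi$ \emph{regular} for $\gamma$ if $\mu(\gamma)\neq0$ and the following two conditions hold.
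\begin{enumerate}
\item[(i)] The cell contains between $1$ and $R$ particles of species $a$, and $Y_\xi\geq1/R$.
\item[(ii)] For every $l\geq R$, the averages of $\ee^{\ii\alpha h}$ over $\{\xi+1,\ldots,\xi+l\}$ and over $\{\xi-l+1,\ldots,\xi\}$ are within $\frac13|\ee^{\ii\alpha}-1||\mu|$ of $\mu$.
\end{enumerate}
The regular cells form a stationary sequence. The $a$-particles have density one almost surely. So, by Step 1, we can fix $R$ such that $0$ is regular with positive probability.

Let $X_L$ and $X_L'$ be the numbers of regular cells in $\{1,\ldots,L\}$ and in $\{2L+1,\ldots,3L\}$. By Birkhoff's theorem, $X_L/L$ and $X_L'/L$ have the same limit, which has positive mean. Hence
\begin{equation}\label{EqManyMoves}
 \liminf_{L\to\infty}L^{-2}\,\E_{\bP}[X_LX_L']>0.
\end{equation}

\emph{Step 3: moving one particle.} An \emph{allowed move} of $\gamma$ takes $z_\xi$ to a point $t\in(\xi',\xi'+1)$. Here $\xi$ and $\xi'$ are regular for $\gamma$, one of them lies in $\{1,\ldots,L\}$, and the other lies in $\{2L+1,\ldots,3L\}$. Let $\chi(\gamma,z,t)$ be the indicator that $z\to t$ is an allowed move of $\gamma$. The move multiplies the density \eqref{EqDLR} by
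\[
 w(\gamma,z_\xi,t)=\ee^{U(t)-U_\xi}|t-z_\xi|^{-\beta}.
\]
The DLR equation in $\Lambda=(0,3L+2)$ gives
\begin{equation}\label{EqMove}
 \E_{\bP}\sum_{z\in\gamma_a\cap\Lambda}\int_\Lambda\chi(\gamma,z,t)\,w(\gamma,z,t)\,\dd t
 =\E_{\bP}\sum_{t\in\gamma_a\cap\Lambda}\int_\Lambda\chi(\gamma^{t\to z},z,t)\,\dd z,
\end{equation}
where $\gamma^{t\to z}$ is $\gamma$ with the particle $t$ moved to $z$.

Each of the $X_LX_L'$ pairs of regular cells can be oriented so that $U_{\xi'}\geq U_\xi$. For that orientation,
\[
 \int_{\xi'}^{\xi'+1}w(\gamma,z_\xi,t)\,\dd t\geq(3L)^{-\beta}\ee^{U_{\xi'}-U_\xi}Y_{\xi'}\geq\frac{(3L)^{-\beta}}R.
\]
By \eqref{EqManyMoves}, the left-hand side of \eqref{EqMove} is at least a positive multiple of $L^{2-\beta}$ for large $L$.

We now show that the right-hand side is bounded. Let $\xi_-<\xi_+$ be the two cells of an allowed move. The move shifts $h$ by $s\in\{\pm1\}$ on $\{\xi_-+1,\ldots,\xi_+\}$, where $s$ depends only on the direction of the move. It changes neither $h$ at the other integers nor $\mu$.

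Suppose that two allowed moves in the same direction, possibly of different configurations, have the same result $\gamma$. Suppose that their left cells satisfy $\tilde\xi_--\xi_-\geq R$. Consider the average of $\ee^{\ii\alpha h}$ for $\gamma$ over $\{\xi_-+1,\ldots,\tilde\xi_-\}$. By (ii) for the first move, it is within $\frac13|\ee^{\ii\alpha}-1||\mu|$ of $\ee^{\ii\alpha s}\mu$. By (ii) for the second move, it is within the same distance of $\mu$. This is impossible, as $\mu\neq0$. The same reasoning applies to the right cells.

So at most $2R^2$ ordered pairs $(\xi,\xi')$ can lead to a given $\gamma$. For each pair there are at most $R+1$ choices of the particle $t$, and $z$ ranges over a cell of length one. The right-hand side of \eqref{EqMove} is thus at most $2R^2(R+1)$. For $\beta<2$ and large $L$, this is a contradiction.
\end{proof}

\end{document}
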